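# Far tails of acceleration and collapsing filaments in randomly forced turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive from the Navier–Stokes equations a lower bound on the far tail of the acceleration of fluid particles. The flow is driven by an arbitrary large-scale force plus a homogeneous Gaussian noise, which may be arbitrarily weak and have any prescribed finite smoothness. At every Reynolds number, accelerations larger than $A$ have probability at least $\exp(-A^{1/50})$ for large $A$, even when the kinetic energy is required to be small. This is incompatible with the multifractal prediction for the far tail. The events that give the bound are particles trapped in a collapsing vortex filament. The proof combines the recently constructed forced blow-up, which we take from the literature, with a new estimate of the probability of following an unstable singular flow.

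---

The acceleration of a fluid particle is among the most intermittent quantities in turbulence, and a severe test for models of small-scale motion. Toschi *et al.* [1], building on [2,3], described it with the multifractal formalism and associated its extreme values with trapping in vortex filaments. In that description a local exponent $h>-1$ and a large-scale velocity $v_0$ produce the acceleration

$$a\sim \frac{\nu^2}{L_0^3}\left(\frac{v_0L_0}{\nu}\right)^{3/(1+h)} .\tag{1}$$

A Gaussian $v_0$ then gives a tail $\exp(-cA^{\vartheta})$ with $\vartheta=2(1+h_{\min})/3$. This is $8/9$ in Kolmogorov's theory and $20/27$ for the She–Lévêque spectrum [4]. Experiments are fitted by $\vartheta\approx0.4$ [5], and later simulations show departures from the predicted moments [6]. Instanton calculations have addressed the tails of vorticity and strain [7,8]. Rigorous work on trajectories gives upper bounds on velocity increments under Eulerian regularity assumptions [9]. We know of no published result that decides whether the tail given by (1) is compatible with the equations. Here we show that, in the presence of weak noise, it is not.

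We consider the periodic cube $[-\frac12,\frac12]^3$, in units with $L_0=\nu=1$:

$$\partial_t u+u\cdot\nabla u+\nabla p=\nabla^2u+f,\qquad f=F+\sigma\xi,\qquad \mathcal L^n\xi=\dot W .\tag{2}$$

Here $\mathcal L=\partial_t+1-\nabla^2$, $n\ge2$ is an integer and $\sigma>0$. The fields $u,F,\xi$ are solenoidal with zero spatial mean, and $\dot W$ is space-time white noise projected on such fields. Thus $\xi$ is a stationary, homogeneous Gaussian field with spectrum $[(1+k^2)^2+\omega^2]^{-n}$.

Throughout, a time derivative counts twice in the order $|\alpha|$ of $\partial^\alpha$, and $C^m$ is the corresponding parabolic Hölder space. Almost surely $\xi\in C^m$ for all $m<2n-5/2$ [10]. The stirring force $F$ may be random and of any size, so the Reynolds number is arbitrary. We ask only that $F$ belong almost surely to the same spaces, as any smooth large-scale force does.

We assume that $F$, $u(0)$ and the past of $\xi$ are jointly independent of $\dot W$ at $t>0$. We also assume that $u$ is almost surely a Leray–Hopf solution on $[0,2]$ with $u(0)\in H^1$. For a stationary solution obeying the strong energy inequality, this holds for almost every choice of the time origin. Neither uniqueness nor global regularity is assumed.

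We write $\mathrm{Prob}$ for probability over the flow and over a point $(x,t)$ chosen uniformly with $0\le t\le2$. In a stationary state this is the one-point law, which is also the law sampled by uniformly seeded tracers. Our lower bounds count only flows that are classical at the times involved. Let $v$ and $a$ be the particle velocity and acceleration, let $\hat v=v/|v|$, and put $v_0=\|u(t)\|_{L^2}$. As in [1], the centripetal and longitudinal accelerations are $a_c=a\times\hat v$ and $a_l=(a\cdot\hat v)\hat v$.

**Main result.** *Let $0<\delta<1/200$ be the exponent of the collapsing solution recalled in Section II. For every $n\ge2$, $\sigma>0$ and $v_*>0$, and all sufficiently large $A$,*

$$\mathrm{Prob}\big(|a_c|>A,\ |a_l|>A,\ v_0\le v_*\big)\ \ge\ \exp(-A^{4\delta})\ \ge\ \exp(-A^{1/50}).\tag{3}$$

*The bound remains true if we also require trapping: during the following time $A^{-2/3}$ the particle makes at least $cA^{\delta/3}$ turns about a fixed axis, and the average of the vector $a_c$ over this window exceeds $A$ in modulus. Moreover, for each lag $0<\Delta\le\frac12$ and all sufficiently large $A$,*

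$$\mathrm{Prob}\big(|v(t)-v(t-\Delta)|>A,\ v_0\le v_*\big)\ \ge\ \exp(-A^{12\delta})\ \ge\ \exp(-A^{3/50}).\tag{4}$$

The exponents do not depend on the forcing, and the noise is in no way adapted to the singular solution.

## I. Weak noise and the probability of a collapse

Put $s=2-t$ and $d(x,t)=|x|+\sqrt s$. Let $U$ be a zero-mean solution of the Navier–Stokes equations for $0\le t<2$, with a force $f_*$ that is smooth up to $t=2$. Suppose that $U$ and $f_*$ vanish for $t\le1$ and that, for some $\beta>0$ and all $\alpha$,

$$|\partial^\alpha U|\le C_\alpha\, d^{-(1+\beta)(1+|\alpha|)} .\tag{5}$$

The length $d^{1+\beta}$ plays the role of a local dissipative scale. The region $d\sim\sqrt\tau$ contains about $\tau^{-5\beta/2}$ space-time cells of that size. We show that this number of cells controls the cost of following $U$.

**Shadowing estimate.** *For every $\gamma>5\beta/2$ and $\eta>0$ there is a constant $C$ such that, for $0<\tau<1$, the following event has probability at least $\exp(-C\tau^{-\gamma})$. The solution $u$ of (2) is classical on $(0,2-\tau]$, and*

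$$|\partial^\alpha(u-U)|\le\eta\, d^{\,3-|\alpha|}\qquad(|\alpha|\le2,\quad 1\le t\le2-\tau).\tag{6}$$

An ordinary stability argument is far too weak for this. It would require $f$ to match $f_*$ with exponential accuracy, which for the noise $\xi$ has a doubly exponentially small probability. Instead we shift the noise so as to cancel its effect only near the singular point, and only above the local dissipative scale. The use of Girsanov's theorem on finitely many determining modes comes from the ergodic theory of two-dimensional flows [11]. What is new is to make the cancellation local in space, time and scale, while keeping it causal.

### Causal filters

Choose $0<\epsilon<\frac12$ with $5\beta/2+\epsilon(1+\beta)\le\gamma$, and set

$$m=2n-\tfrac52-\epsilon,\qquad \mu=m+2>3 .$$

Let $T\le2-\tau$, and let $\|\cdot\|_q$ be the $C^q$ norm for times $t\le T$. Constants below do not depend on $T$ or $\tau$.

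Take a smooth kernel $\varphi$ with compact support in $t>0$, unit integral, and vanishing moments of orders $1,\dots,2n+2$. Put $\varphi_j=2^{5j}\varphi(2^jx,4^jt)$ and

$$D_0y=\varphi_0*y,\qquad D_jy=(\varphi_j-\varphi_{j-1})*y\quad(j\ge1).$$

These filters use only the past of $y$, and $y=\sum_jD_jy$. For non-integer $0<q\le\mu$, Taylor's formula gives

$$|\partial^\alpha D_jy|\le C_\alpha2^{j(|\alpha|-q)}\|y\|_q .\tag{7}$$

Conversely, if $|\partial^\alpha y_j|\le B\,2^{j(|\alpha|-q)}$ for $|\alpha|\le q+2$, then $\|\sum_jy_j\|_q\le CB$. This is the usual dyadic description of Hölder spaces.

Let $\Pi$ be the projection on solenoidal fields of zero mean. Splitting a tensor $G$ into dyadic wavenumber shells gives, for any $\ell>0$,

$$\|\Pi\nabla\!\cdot G\|_\infty\le C\big(\ell^{-1}\|G\|_\infty+\ell\|\nabla^2G\|_\infty\big).\tag{8}$$

The same inequality holds in $\mathbb R^3$ for the Leray projection. Applying (8) to $\partial^\alpha D_jG$ with $\ell=2^{-j}$ shows that $\Pi\nabla\cdot$ maps $C^{\mu-1}$ to $C^m$. The Schauder estimate for the heat equation [10] then gives, for fields vanishing at $t\le0$,

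$$(\partial_t-\nabla^2)y=g-\Pi\nabla\!\cdot G\quad\Longrightarrow\quad \|y\|_\mu\le C_0\big(\|g\|_m+\|G\|_{\mu-1}\big).\tag{9}$$

### The initial state

Choose $M$ so that the event

$$\mathcal E=\{\|u(0)\|_{H^1}\le M,\ \ \|f\|_{C^m(0\le t\le2)}\le M\}$$

has probability at least $\frac12$. On $\mathcal E$ there is a strong solution $u^0$ on an interval $[0,t_1]$, with $t_1=t_1(M)\le\frac12$ [12]. By parabolic regularity, its $C^\mu$ norm on $[t_1/4,t_1]$ is bounded in terms of $M$.

Let $\psi(t)$ be smooth, equal to $1$ for $t\le t_1/2$ and to $0$ for $t\ge t_1$. The field $V=\psi u^0$ solves the Navier–Stokes equations with force $f-g$, where

$$g=(1-\psi)f-\psi'u^0+(\psi-\psi^2)\,\Pi\nabla\!\cdot(u^0\otimes u^0).$$

The field $g$ vanishes for $t\le t_1/2$. There is $M'=M'(M)$ that bounds both $\|g\|_m$ and the $C^\mu$ norm of $V$ for $t\ge t_1/4$.

### Local cancellation

Let $\kappa=2^{-J}$, with $J\ge3$ to be chosen. For $j>J$ define

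$$R_j=\tfrac18\,(\kappa2^j)^{-1/(1+\beta)},\qquad \chi_j=\chi(|x|/R_j)\,\chi(s/R_j^2),$$

where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Note that $2^{-j}\le R_j\le\frac18$.

To localize a solenoidal field $y$ we cut off its vector potential, a standard device also used in [13]:

$$E_jy=\nabla\times(\chi_j\mathcal Ay)=\chi_jy+\nabla\chi_j\times\mathcal Ay,\qquad \mathcal Ay=\int_0^1\lambda\,y(\lambda x,t)\times x\,d\lambda .$$

The field $E_jy$ is solenoidal, has zero mean, and equals $y$ where $d\le R_j$. For $j\le J$ we let $E_j$ be the identity.

On the support of $\chi_j$ the operator $\mathcal A$ contributes a factor $R_j$, which compensates the factor $R_j^{-1}$ from $\nabla\chi_j$. Each further derivative costs at most $C2^j$ per unit of order, because $R_j^{-1}\le2^j$. Hence $E_jD_jy$ also satisfies (7), with constants independent of $\kappa$.

We now split $y=z+w$, where

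$$z=\sum_{j\ge0}E_jD_jy,\qquad w=\sum_{j>J}w_j,\qquad w_j=(1-E_j)D_jy .\tag{10}$$

For $t\le2-\tau$, the only terms with $j>J$ that contribute to $z$ are those with $2R_j^2\ge\tau$. Thus $z$ is a finite sum of smooth fields.

The field $w_j$ vanishes where $d\le R_j$. On its support, therefore,

$$d^{-(1+\beta)}\le C\kappa2^j .\tag{11}$$

By (5) and (11), $|\partial^\alpha U|\le C_\alpha\kappa\,2^{j(1+|\alpha|)}$ on that support. Leibniz's rule gives

$$|\partial^\alpha(U\otimes w_j)|\le C_\alpha\,\kappa\,2^{j(|\alpha|-\mu+1)}\|y\|_\mu .$$

Summing over $j$, and using also that $w$ contains only $j>J$, we find

$$\|U\otimes w\|_{\mu-1}+\|w\|_{\mu-1}\le C\kappa\|y\|_\mu .\tag{12}$$

This is the central estimate. The coupling to the singular flow is small, uniformly up to the singular time.

Define

$$N(w)=(U+V)\otimes w+w\otimes(U+V)+w\otimes w .$$

We solve

$$(\partial_t-\nabla^2)y=g-\Pi\nabla\!\cdot N(w)\tag{13}$$

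among solenoidal zero-mean fields $y$ that vanish for $t\le t_1/2$, with $w$ given by (10). Since $C^{\mu-1}$ is an algebra, (12) yields

$$\|N(w)\|_{\mu-1}\le C\kappa\,(1+M'+\|y\|_\mu)\,\|y\|_\mu ,$$

together with the corresponding Lipschitz bound. By (9), for small $\kappa$ the iteration for (13) is a contraction of the ball $\|y\|_\mu\le2C_0M'$. The choice of $\kappa$ is independent of $\tau$. Every operation in the iteration is causal. Hence the solution at time $t$ depends only on $u(0)$ and on $f$ up to time $t$, and not on $T$.

The fields $U$ and $V$ have disjoint supports in time. Substituting $w=y-z$ in (13), we see that $V+U+w$ is a strong solution with initial value $u(0)$ and force $f+f_c$, where

$$f_c=\Pi f_*-(\partial_t-\nabla^2)z .\tag{14}$$

By (11), only indices with $2^{-j}\le C\kappa d^{1+\beta}$ contribute to $w$ at a given point. For $|\alpha|\le2$ this gives

$$|\partial^\alpha w|\le CM'(\kappa d^{1+\beta})^{\mu-|\alpha|}.$$

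Since $\mu>3$ and $V=0$ for $t\ge1$, the solution $V+U+w$ satisfies (6) once $\kappa$ is small enough. We now fix $\kappa$.

### The cost of the shift

The field $f_c$ is smooth, solenoidal, of zero mean, and vanishes near $t=0$. Adding it to $f$ therefore amounts to adding $b=\sigma^{-1}\mathcal L^nf_c$ to $\dot W$.

The force $f_*$ and the terms $j\le J$ of $z$ contribute a constant to the space-time $L^2$ norm of $b$. A term with $j>J$ is bounded pointwise by $C2^{j(2n+2-\mu)}=C2^{j(5/2+\epsilon)}$, and its support has volume at most $CR_j^5$. Its $L^2$ norm is thus at most

$$C\,2^{j(5/2+\epsilon)}R_j^{5/2}\le C'R_j^{-5\beta/2-\epsilon(1+\beta)} .$$

These bounds form a geometric series, which stops at $2R_j^2\ge\tau$. Hence

$$\int_0^T\|b\|_{L^2}^2\,dt\le C\tau^{-\gamma}.\tag{15}$$

We use this $b(t)$ as long as $t\le2-\tau$, $\|u(0)\|_{H^1}\le M$, and the $C^m$ norm of $f$ on $[0,t]$ is at most $M$. Otherwise we put $b(t)=0$. By causality $b$ is adapted, and (15) holds for every realization. Let

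$$Z=\exp\Big(-\int\langle b,dW\rangle-\tfrac12\int\|b\|_{L^2}^2\,dt\Big).$$

By Girsanov's theorem [14], the triple $(u(0),F,\ \text{past of }\xi)$ together with $\dot W+b$ has, under the measure weighted by $Z$, the same law as that triple together with $\dot W$ under the original measure.

Let $\mathcal G$ be the event that the strong solution exists up to time $2-\tau$ and satisfies (6). On $\mathcal E$ the shifted noise produces such a solution. Therefore

$$\mathbb P(\mathcal G)\ \ge\ \mathbb E[Z\,1_{\mathcal E}]\ \ge\ \frac{\mathbb P(\mathcal E)^2}{\mathbb E[Z^{-1}]}\ \ge\ \tfrac14\exp(-C\tau^{-\gamma}).$$

The second step is the Cauchy–Schwarz inequality. The third uses (15) and the fact that $Z^{-1}\exp(-\int\|b\|_{L^2}^2dt)$ has mean one. On $\mathcal G$, weak–strong uniqueness [12] identifies $u$ with the strong solution. This proves the shadowing estimate.

## II. Acceleration tails and filament collapse

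For $U$ we take the forced blow-up solution constructed by OpenAI [15], in the form given by Lei and Ren [16,17]. These are recent preprints. We use their conclusions without re-deriving them.

After a shift of time, they provide an exponent $0<\delta<1/200$ and a finite-energy solution $U$ on $\mathbb R^3\times[0,2)$ with a smooth, compactly supported force $f_*$. The solution is supported in a fixed compact set, and both fields vanish for $t\le1$. In cylindrical coordinates $(r,\theta,x_3)$, put $\varrho=r+|x_3|^{1/(1-\delta)}+\sqrt s$. We use three properties.

**(a)** All derivatives of $U$ remain bounded away from the point $(x,t)=(0,2)$. See Theorem 3.1 of [15] and its summary in [18].

**(b)** For some $B$, $\ |U|\le C\varrho^{-1-\delta}(1+|\log\varrho|)^B$. This is the pointwise bound used to prove finiteness of the energy in [17], Eq. (9.7).

**(c)** For small $\varrho$ and $r\ge C_e(|x_3|^{1/(1-\delta)}+\sqrt s)$, with $C_e$ a constant, the flow is an exact circular swirl:

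$$U=K\,e_\theta,\qquad K=r^{-1-\delta}H(s/r^2),\qquad H(q)=c_0\int_0^\infty e^{-\lambda}\lambda^{\delta/2}(1+4q\lambda)^{-\delta/2}d\lambda,\tag{16}$$

with $c_0>0$. This is the heat exterior of [16], Part I, Theorem 1.2(vi), which the later corrections leave unchanged. The function $H$ is smooth on $[0,\infty)$, with $H>0$ and $H'<0$.

The Navier–Stokes rescaling about the singular point preserves (a)–(c), with new constants, while shrinking the support and the energy. We may thus place the solution inside the periodic cube and assume $\|U(t)\|_{L^2}\le v_*/2$.

### Derivatives of the collapsing flow

We first show that (5) holds with $\beta=2.1\,\delta$. Write $\rho=d^{1+\beta}$. We must prove

$$|\partial_t^i\nabla^kU|\le C_{ik}\,\rho^{-1-2i-k},\tag{17}$$

where $\nabla^k$ denotes any spatial derivative of order $k$. By (a), only small $d$ needs attention. We work in $\mathbb R^3$.

We have $\varrho\ge c\,d^{1/(1-\delta)}$ and $1+\beta>(1+\delta)/(1-\delta)$, so (b) gives $|U|\le C/\rho$. The same bound holds on the backward parabolic cylinder of radius $\rho/4$ about the given point. After rescaling, the interior estimates for bounded solutions [19] give (17) for $i=0$.

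Time derivatives are more delicate, because the pressure could transmit rapid variations of the core to distant points. Property (c) prevents this. Assume (17) up to order $i$ in time, and put $G=\partial_t^i(U\otimes U)$. Then $|\nabla^kG|\le C\rho^{-2-2i-k}$, and

$$\partial_t^{i+1}U=\nabla^2\partial_t^iU+\Pi\,\partial_t^if_*-\Pi\nabla\!\cdot G .\tag{18}$$

Fix a point $(x_0,t)$, and let $d$ and $\rho$ now denote their values there. It suffices to bound $\nabla^k\Pi\nabla\!\cdot G$ at $x_0$ by $C\rho^{-3-2i-k}$. Let $c_1$ be a small constant.

If $\sqrt s\ge c_1d$, the bounds on $G$ hold throughout space with this value of $\rho$. Then (8), with $\ell=\rho$, gives the result.

If $\sqrt s<c_1d$, then $d/2\le|x_0|\le d$. Split $G=G'+G''$ with $G'=\chi(16|x|/d)\,G$. The part $G''$ is again handled by (8). In the shell $d/4\le|x|\le2d$,

$$\Pi\nabla\!\cdot G'(x)=\int\Gamma(x-x')\,G'(x')\,dx',$$

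where $\Gamma$ is real analytic away from the origin and homogeneous of degree $-4$.

Expand $\Gamma(x-x')$ in $x'$ through order $P-1$, with $P>(1+\beta)(2+2i)$. This writes the integral as a multipole field $Y$ plus a remainder. In the shell, the derivatives of order $k$ of the remainder are at most

$$C\,d^{-4-k-P}\int_{|x'|\le d/8}|x'|^{\,P-(1+\beta)(2+2i)}dx'\ \le\ C\,d^{-1-k}\rho^{-2-2i}\ \le\ C\rho^{-3-2i-k}.$$

If $c_1$ and $c_2$ are small, the ball $\mathcal B$ of radius $c_2d$ centred at $(d,0,0)$ lies in the region (c). There (16) and (18) give

$$|\Pi\nabla\!\cdot G|\le Cd^{-3-2i-\delta}\le C\rho^{-3-2i}.$$

Subtracting the contributions already estimated, we find $|Y|\le C\rho^{-3-2i}$ on $\mathcal B$.

Now $Y$ belongs to a fixed finite-dimensional, dilation-invariant space of fields that are analytic on $\mathbb R^3\setminus\{0\}$. The supremum over a ball is a norm on this space. Equivalence of norms and scaling give $|\nabla^kY|\le Cd^{-k}\rho^{-3-2i}$ in the whole shell. This completes the induction and proves (17).

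### Particles trapped by the filament

Apply the shadowing estimate with $\gamma=11\delta/2$, which exceeds $5\beta/2$, and with $\eta=v_*/16$. On the resulting event $u=U+w$ for $1\le t\le2-\tau$. Since $d<2$ at those times, $v_0\le v_*$.

Let $C_1=4C_e$. For small $\tau$, the region

$$\Omega_\tau=\{\tau\le s\le3\tau,\quad C_1\sqrt\tau\le r\le4C_1\sqrt\tau,\quad |x_3|\le2\sqrt\tau\}$$

lies within the domain of (16). We write $\asymp$ for equality up to constants independent of $\tau$. In $\Omega_\tau$,

$$K\asymp\tau^{-(1+\delta)/2},\qquad \frac{K^2}{r}\asymp\tau^{-3/2-\delta},\qquad \partial_tK\asymp\tau^{-(3+\delta)/2},\qquad |\nabla U|\le C\tau^{-1-\delta/2}.$$

The acceleration of the flow $U$ is $\partial_tK\,e_\theta-(K^2/r)\,e_r$. By (6), $w$, $\nabla w$ and $\partial_tw$ are $O(\tau^{3/2})$, $O(\tau)$ and $O(\tau^{1/2})$ respectively. The acceleration of $u$ therefore differs from that of $U$ by

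$$\partial_tw+U\cdot\nabla w+w\cdot\nabla U+w\cdot\nabla w=O(\tau^{(1-\delta)/2}),$$

while $\hat v=e_\theta+O(\tau^{2+\delta/2})$. It follows that, as $\tau\to0$,

$$a_c=-\frac{K^2}{r}\,e_3+o(1),\qquad a_l=\partial_tK\,e_\theta+o(1).\tag{19}$$

Consider the particles that start from

$$2\tau\le s\le3\tau,\qquad 2C_1\sqrt\tau\le r\le3C_1\sqrt\tau,\qquad |x_3|\le\sqrt\tau .$$

This set has space-time volume $\asymp\tau^{5/2}$. The radial and axial velocities of the particles are $O(\tau^{3/2})$, so they remain in $\Omega_\tau$ for a time $\tau$. Their angular velocity is $\asymp\tau^{-1-\delta/2}$, so they complete $\asymp\tau^{-\delta/2}$ turns. By (19), $a_c$ keeps the direction $-e_3$ up to a vanishing error, and its average over the window is $\asymp\tau^{-3/2-\delta}$.

Take $\tau=A^{-2/3}$. Then

$$|a_c|\asymp A^{1+2\delta/3},\qquad |a_l|\asymp A^{1+\delta/3},$$

and the number of turns is $\asymp A^{\delta/3}$. For large $A$ all the requirements of (3) and of the trapping statement are met. The probability is at least

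$$c\,A^{-5/3}\exp(-CA^{11\delta/3})\ \ge\ \exp(-A^{4\delta}).$$

This proves (3). Restricting $\theta$ to a sector, and relabelling the axes if needed, gives the same bound for each Cartesian component of $a$.

For the increments take $\tau=A^{-2}$. A particle in $\Omega_\tau$ has speed $\asymp A^{1+\delta}$. At the earlier time $t-\Delta$ we have $d\ge\sqrt\Delta$ everywhere, so (5) and (6) bound its speed by a constant depending on $\Delta$. The increment thus exceeds $A$, with probability at least $cA^{-5}\exp(-CA^{11\delta})$. This proves (4) and completes the proof of the main result.

### Comparison with the multifractal prediction

A tail $\exp(-cA^{2(1+h_{\min})/3})$ is compatible with (3) only if $h_{\min}\le-0.97$. The Kolmogorov and She–Lévêque predictions, as well as the fitted exponent $0.4$, must therefore fail at sufficiently large $A$. Taking $A=p^{50}$ in (3) gives, for large $p$,

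$$\langle|a|^p\rangle\ge(p^{50}/e)^p,$$

whereas the She–Lévêque tail gives growth like $p^{27p/20}$, up to a factor $C^p$.

A different choice of spectrum cannot repair the prediction. If $v_0\le\nu/L_0$, Eq. (1) bounds the acceleration by a multiple of $\nu^2/L_0^3$ for every $h>-1$. Yet (3) holds under exactly this restriction. Likewise, for $h\ge0$ the multifractal velocity increments are at most of order $v_0$, in contrast with (4). Extreme Lagrangian events do not require a large fluctuation of the large-scale velocity.

## III. Conclusions

We have studied single-particle statistics for Navier–Stokes flows with an arbitrary stirring force and weak Gaussian noise. We found that:

(i) the flow follows a singular solution obeying (5) at a cost set by its number of dissipative space-time cells, however unstable that solution is;

(ii) the tail of the acceleration is at least $\exp(-A^{1/50})$, and that of the velocity increments at least $\exp(-A^{3/50})$, so the multifractal far tail is not the true one;

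(iii) the acceleration bound is already supplied by particles that make many turns around a filament with persistent centripetal acceleration, the kind of event singled out in [1].

Statement (i) is independent of the blow-up constructions. Statements (ii) and (iii) rely on them through properties (a)–(c). The exponent $4\delta$ improves with $\delta$. If those properties are available for arbitrarily small $\delta$, the same proof excludes every stretched-exponential tail.

The results are lower bounds, and we do not determine the exact tail. We have not estimated the threshold in $A$, which depends on the Reynolds number and on the noise. There is thus no conflict with the agreement found in [1] up to about seventy standard deviations. The noise must also reach small scales. Forcing confined to finitely many modes, including the constant-energy scheme of [1], is not covered, and a collapse of this type cannot be driven by an analytic force [18].
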